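\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\oAg}{\overline{\calA}_g}
\newcommand{\oGg}{\overline{\calG}_g}
\newcommand{\T}{\Theta}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Sp}{\operatorname{Sp}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
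\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[The exact complexity of the zero section]{The exact complexity of the zero section of the universal semiabelic variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grushevsky and Zakharov expressed the zero section of the universal abelian variety, extended over the degenerations of torus rank one, as a polynomial in classes of codimension at most two. We extend their formula over the standard degenerations of torus rank at most $r$, and prove that the least possible bound on the codimension of the classes in any such formula is exactly $\min(g,2r)$. Thus, for every $g$, the zero section is indecomposable on any compactification that contains the standard degenerations.

On the universal semiabelian scheme over the whole second Voronoi compactification, we show that classes of codimension at least $g-1$ are needed, and that this bound is attained for every even $g$. This is the optimal form of a conjecture of Molcho, Pandharipande and Schmitt.
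\end{abstract}
\maketitle

\section*{Introduction}
Let $\calX_g\to\calA_g$ be the universal family of principally polarized abelian varieties (ppav). It follows from the work of Deninger and Murre \cite{DM} that the class $Z_g$ of its zero section equals $\T^g/g!$, so this cycle of codimension $g$ is built from a single divisor. Grushevsky and Zakharov \cite{GZ} found that little more is needed over the first boundary stratum. On Mumford's partial compactification $\calX_g'\to\calA_g'$, the class $Z_g$ is an explicit polynomial in $\T$, the boundary divisor $D$, and one class $\Delta$ of codimension two. Bae, Feusi, Iribar L\'opez and Molcho \cite{BFIM} recently pointed out an oversight in the original argument, and gave a complete proof. For Jacobians, the corresponding formulas are those for the double ramification cycle, see \cite{JPPZ}, \cite{BMP}.

Molcho, Pandharipande and Schmitt \cite{MPS} asked how much of this simplicity survives deeper in the boundary. Using computer calculations on moduli spaces of curves, they showed that over the second Voronoi compactification divisors do not suffice for $g\ge3$, and that classes of codimension at most two do not suffice for $g\ge 7$. Their Conjecture~A predicts that no bound on the codimension works for all $g$.

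Our aim is to find the exact bound. The difficulty is that a lower bound must exclude formulas involving arbitrary classes, while the Chow and cohomology rings in question are unknown. On the compactified family we get around this by constructing a homology class that annihilates every product, but not $Z_g$. On the semiabelian scheme we show instead that all algebraic classes in the relevant range are tautological in cohomology, and then prove a linear independence statement.

\section{Statement of results}
We work over $\CC$, with rational coefficients. Chow rings of singular stacks are operational. A class is \emph{decomposable} if it is a sum of products of two classes of positive degree. For a family $X$ with zero section of class $Z_g$, the \emph{complexity} $\kappa(X)$ is the least $k$ such that $Z_g$ lies in the subalgebra of $A^*(X)$ generated by the classes of codimension at most $k$.

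A cone of quadratic forms is \emph{standard} if it is spanned by the squares of part of a basis of $\ZZ^g$. For $0\le r\le g$ let $\calA_g^{[r]}$ be the partial toroidal compactification given by the standard cones of dimension at most $r$. It is an open part of both the perfect cone and the second Voronoi compactification. It carries a semiabelian scheme $\calG_g^{[r]}$, and a compactified family $\calX_g^{[r]}\supset\calG_g^{[r]}$ with irreducible fibers, which is locally a product of at most $r$ nodal degenerations $u_iv_i=q_i$ and a smooth factor. In particular $\calX_g^{[1]}=\calX_g'$.

Write $a_i,b_i$ for the local branches $u_i=0$ and $v_i=0$ of the boundary. A polynomial that is invariant under permuting the pairs $(a_i,b_i)$, and under each exchange $a_i\leftrightarrow b_i$, defines a Chow class (see Section~\ref{sec:notation}). For $k+l>0$ we put
$$
p_{k,l}:=\sum_i(a_i+b_i)^k(a_ib_i)^l\in A^{k+2l}(\calX_g^{[r]}),
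$$
so that $p_{1,0}=D$ and $p_{0,1}=\Delta$. Let $\T$ be the theta class trivialized along the zero section. Finally, let $\mathfrak B$ be the linear map that replaces $t^m$ by the Bernoulli number $B_m$ (with $B_1=-1/2$), and set
$$
F(a,b):=\mathfrak B\exp\Big(-\frac{(t+1)^2a+t^2b}{2}\Big).
$$
This series is symmetric, since $\mathfrak B$ is invariant under $t\mapsto-1-t$.

\begin{thm}\label{thm:main}
Let $1\le r\le g$.
\begin{enumerate}
\item In $A^g(\calX_g^{[r]})$ we have
\begin{equation}\label{eq:main}
Z_g=\Big[e^{\T}\prod_iF(a_i,b_i)\Big]_g,
\end{equation}
where $[\,\cdot\,]_g$ is the part of degree $g$. The right hand side is a polynomial in $\T$ and the classes $p_{k,l}$ with $k+l\le r$.
\item No formula uses classes of smaller codimension:
$$
\kappa(\calX_g^{[r]})=\min(g,2r).
$$
In fact $Z_g$ does not lie in the subalgebra of $H^*(\calX_g^{[r]})$ generated by all cohomology classes of degree less than $2\min(g,2r)$.
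\end{enumerate}
\end{thm}

\begin{rem}
For $r=1$, formula \eqref{eq:main} is \cite[Theorem A]{BFIM}, which is shown there to agree with \cite[Theorem 1.1]{GZ}. Our proof of \eqref{eq:main} uses neither result. The product shape is the one suggested by Pixton's formula \cite{JPPZ} for irreducible nodal curves. That divisors are not enough for $r=1$ was noticed in \cite{MPS}.
\end{rem}

Restricting to an open subset, we obtain the following.

\begin{cor}\label{cor:indec}
Let $g\ge1$, and let $\overline{\calX}_g$ be any compactification or partial compactification of $\calX_g^{[\lceil g/2\rceil]}$. Then every Chow or cohomology class on $\overline\calX_g$ that extends the class of the zero section is indecomposable.
\end{cor}

\begin{rem}
The corollary applies to the compactifications of the coarse space of $\calX_g$ obtained by normalizing its closure in the perfect cone or the second Voronoi compactification of $\calA_{g+1}$. Indeed, $\calX_g^{[g]}$ corresponds to the cone spanned by the forms $y_0^2$, $y_i^2$, $(y_0-y_i)^2$, which is a face of the principal cone, and so belongs to both fans. Some condition on the model is necessary: by \eqref{eq:main} and \cite{MPS}, the class $Z_g$ becomes a polynomial in divisors after a toroidal blow-up of $\calX_g^{[g]}$.
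\end{rem}

The conjecture in \cite{MPS} concerns the semiabelian scheme. Let $\oAg$ be the normalization of the main component of Alexeev's stack \cite{Ale}, whose coarse space is the second Voronoi compactification. Let $\oGg\to\oAg$ be its universal semiabelian scheme, which restricts to $\calG_g^{[g]}$ over the standard cones.

\begin{thm}\label{thm:semi}
Let $g\ge2$.
\begin{enumerate}
\item For $1\le r\le g$ we have $\kappa(\calG_g^{[r]})=\min(g-1,r)$.
\item We have $\kappa(\oGg)\ge g-1$, with equality if and only if $\lambda_g$ is decomposable in $A^*(\oAg)$. In particular $\kappa(\oGg)=g-1$ for every even $g$.
\end{enumerate}
\end{thm}

\begin{rem}
Part (2) contains Conjecture A of \cite{MPS}. For odd $g$ it leaves the two values $g-1$ and $g$, and we do not decide between them. Part (1) shows that the standard cones alone cannot give a better lower bound.
\end{rem}

Section~\ref{sec:notation} collects the background. Formula \eqref{eq:main} is proved in Section~\ref{sec:formula}. In Section~\ref{sec:characters} we construct ring homomorphisms from the cohomology of $\calX_d'$, and in Section~\ref{sec:primitive} we assemble them to finish the proof of Theorem~\ref{thm:main}. The two parts of Theorem~\ref{thm:semi} are proved in Sections~\ref{sec:semi} and~\ref{sec:voronoi}.

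\section{Notation and known results}\label{sec:notation}
We denote by $\EE$ the Hodge bundle, by $\lambda_i$ its Chern classes, and by $\calX_h^s$ the $s$-fold fiber power of $\calX_h\to\calA_h$.

\subsection{The standard family}
We refer to \cite{FC} for toroidal compactifications. Put $\e(t)=e^{2\pi it}$. The functions $q_i=\e(\tau_{ii})$ and $\tau_{ij}$, $i<j$, embed $\HH_g/\ZZ^g$ in an affine space, and the interior of the closure of the image is an \'etale chart covering $\calA_g^{[g]}$. Let $w_i=\e(z_i)$ for $z\in\CC^g$. Over this chart, $\calX_g^{[g]}$ is the quotient by the translations $z\mapsto z+\tau m$, $m\in\ZZ^g$, of a fiber product of $g$ infinite chains. The $i$-th chain has the charts $(w_iq_i^{-m_i},\,q_i^{m_i+1}w_i^{-1})$. Every point is represented in the \emph{basic chart}
$$
u_i=w_i,\qquad v_i=q_i/w_i,
$$
and $\calG_g^{[g]}$ is the complement of the loci $u_i=v_i=0$. Block diagonal period matrices give associative and commutative product maps
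\begin{equation}\label{eq:product}
\calX_g^{[r]}\times\calX_{g'}^{[r']}\to\calX_{g+g'}^{[r+r']},
\end{equation}
under which $Z_{g+g'}$ pulls back to $Z_g\times Z_{g'}$.

We regard $a_i$, $b_i$ and $x_i:=a_i+b_i$ as the orders of $u_i$, $v_i$ and $q_i$, that is, as linear functions on the cones of the boundary. An invariant polynomial in the $a_i,b_i$ is then a piecewise polynomial on the cone complex. Piecewise polynomials map to the Chow ring by a ring homomorphism that commutes with toroidal pullback \cite{MPS}, \cite{HS}. On $\calX_g^{[r]}$ the class depends only on the restriction of the polynomial to $r$ pairs of variables.

The class $2\T$ is the first Chern class of the line bundle $\calL$ of Jacobi forms of weight zero and index one, whose sections satisfy $f(z+\tau m)=\e(-m^t\tau m-2m^tz)f(z)$. Let $\psi_i$ be the convex function given by
$$
2\psi_i(y)=(2m+1)y-m(m+1)x_i\quad\text{for }mx_i\le y\le(m+1)x_i .
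$$
Along the boundary, $\calL$ is locally generated by the monomial of order $-2\sum\psi_i(\operatorname{ord}w_i)$. On the basic chart this monomial is $\prod u_i^{-1}$. The bundle $\calL$ is relatively ample.

\subsection{The boundary in torus rank one}
Let $d\ge2$ and $h=d-1$. On $\calX_h^2$ we have the theta classes $T_1,T_2$ of the two factors and the Poincar\'e class $P$. The shift $(\beta,b)\mapsto(\beta+b,b)$ induces an automorphism $s$ of the cohomology, with
$$
s(T_1)=T_1+P+T_2,\qquad s(P)=P+2T_2,\qquad s(T_2)=T_2 .
$$
We use the following facts from \cite[Sections 2--4]{GZ}. The boundary of $\calX_d'$ is the image of a $\PP^1$-bundle $\widetilde Y\to\calX_h^2$, two sections of which are glued by the shift. We have $H^*(\widetilde Y)=H^*(\calX_h^2)[\xi]/(\xi^2-\xi P)$, and restricting to these sections amounts to setting $\xi=0$ and $\xi=P$. Hence the pullback $\alpha_0+\xi\alpha_1$ of any class on $\calX_d'$ satisfies
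\begin{equation}\label{eq:glue}
s(\alpha_0)=\alpha_0+P\alpha_1 .
\end{equation}
The pullbacks of $\T$, $D$ and $\Delta$ are, respectively,
\begin{equation}\label{eq:restrict}
\xi+T_1-P/2,\qquad -2T_2,\qquad -4\xi T_2-P^2+2PT_2 .
\end{equation}
The relations among $T_1,P,T_2$ on a fiber of $\calX_h^2\to\calA_h$ form the ideal $I\subset\mathsf R:=\QQ[T_1,P,T_2]$ generated by the coefficients of the polynomial $(T_1+nP+n^2T_2)^d$ in $n$ \cite[Theorem 3.1]{GZ}.

\subsection{Cohomology of fiber powers}
The eigenspaces of multiplication by an integer give a bigraded ring decomposition
\begin{equation}\label{eq:DM}
H^*(\calX_h^s)=\bigoplus_{p,q}H^p(\calA_h,R^q),
\end{equation}
where $R^q$ is the local system of the cohomology of the fibers \cite{DM}. By the first fundamental theorem for $\Sp_{2h}$ \cite{Wey}, the invariants in $R^*$ are generated by theta and Poincar\'e classes. For $s=2$ they thus form the ring $\mathsf R/I$.

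Let $V$ be an irreducible algebraic representation of $\Sp_{2h}$. For $h\ge2$ we have $H^1(\calA_h,V)=0$ \cite[\S16]{BMS}, and $H^2(\calA_h,\QQ)$ is one-dimensional, spanned by $\lambda_1$. For $h\ge3$ and $V$ nontrivial we have $H^2(\calA_h,V)=0$, by Borel's theorem in the range given in \cite{Tsh}. The first two facts show that $H^2(\calX_d')$ is spanned by $\lambda_1$, $\T$ and $D$ for $d\ge2$.

\subsection{A vanishing lemma}
The following is the degenerate form of a classical fact \cite[\S8]{Mum}.

\begin{lem}\label{lem:acyclic}
Let $(G,Y,L)$ be the polarized stable semiabelic variety given by a point of $\oAg$. For $0\ne z\in G$, the bundle $\calN_z=t_z^*L\otimes L^{-1}$ has no cohomology.
\end{lem}
\begin{proof}
Let $G$ be an extension of the abelian variety $A$ by the torus $T$ with character lattice $M$. By \cite{AN}, \cite{Ale}, we have $Y=Y'/M$, where $Y'$ is a union of projective toric bundles $Y_\delta\to A$ indexed by the cells $\delta$ of a periodic decomposition of $M_\RR$. The sheaf $\calO_{Y'}$ is resolved by the cellular complex with terms $\bigoplus_{\operatorname{codim}\delta=i}\calO_{Y_\delta}$. The pullback of $L$ to $Y'$ is the tensor product of a $G$-linearized bundle and a principal polarization of $A$, and $m\in M$ changes its $T$-linearization by the character $m$.

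If $z\notin T$, then on each $Y_\delta$ the bundle $\calN_z$ comes from a nontrivial element of $\operatorname{Pic}^0(A)$, and so has no cohomology. If $z\in T$, then $\calN_z$ is the flat bundle attached to a nontrivial character of $M$. The first page of the spectral sequence of the resolution is then $H^*(A,\calO)$ tensored with the cellular chain complex of the torus $M_\RR/M$, with coefficients in a nontrivial local system of rank one. This complex is exact.
\end{proof}

\section{The zero section of the standard family}\label{sec:formula}
As in \cite{DM}, \cite{BMP} and \cite{BFIM}, we obtain $Z_g$ from the direct image of the Poincar\'e bundle. We compute this direct image by extrapolating from its positive twists, which are bundles of theta functions.

Put $X=\calX_g^{[g]}$. Let $W$ be the normalized closure of the graph of addition in the triple fiber power of $X$. Let $p,p',\mu:W\to X$ be the maps $(z,z')\mapsto z,\ z',\ z+z'$. Write $w_i'=\e(z_i')$ and $y_i=\operatorname{ord}w_i'$. Over the basic chart, $W$ is described by subdividing each $y_i$-line at the points $mx_i$ and $mx_i+b_i$, $m\in\ZZ$. Thus $W$ is smooth, and $p$ is projective and is locally a product of families of nodal curves, with smoothing parameters $u_i$ or $v_i$. In particular $p$ is flat, and $\omega_{W/X}=p^*\det\EE$.

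The Poincar\'e bundle extends to the line bundle $\calP$ on $W$ generated by the monomials of order $-\sum\big(\psi_i(a_i+y_i)-\psi_i(a_i)-\psi_i(y_i)\big)$. It has $c_1(\calP)=\mu^*\T-p^*\T-p'^*\T$. For even $n\ge0$ we set
$$
M_n=\calP\otimes p'^*\calL^{n/2},\qquad V_n=Rp_*M_n .
$$

\begin{lem}\label{lem:V0}
We have $\ch_g(V_0)=(-1)^gZ_g$.
\end{lem}
\begin{proof}
Over $\calX_g$, the complex $V_0$ is a line bundle on the zero section, placed in degree $g$ \cite[\S13]{Mum}. It therefore suffices to show that $\calP$ has no cohomology on $p^{-1}(z)$ when $z$ is off the zero section. For $z\in\calG_g^{[g]}$ the bundle $\calP$ restricts to $\calN_z$, and Lemma~\ref{lem:acyclic} applies.

Otherwise $u_i=v_i=0$ at $z$ for some $i$. The function $\psi_i(a_i+y)-\psi_i(y)$ has slope $0$ on $[0,b_i]$ and slope $1$ on $[b_i,x_i]$. So $\calP$ has degrees $1$ and $-1$, alternately, on the components of the $i$-th chain. The fiber is accordingly a union $Y^+\cup Y^-$ of two $\PP^1$-bundles meeting along two disjoint sections, and $\calP$ has degree $\pm1$ on the rulings of $Y^\pm$. Both $\calP|_{Y^-}$ and $\calP|_{Y^+}(-Y^+\cap Y^-)$ have degree $-1$ on the rulings, so they have no cohomology. The restriction of $\calP$ to the fiber is an extension of the first by the second.
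\end{proof}

\begin{prop}\label{prop:theta}
Let $n\ge2$ be even, and let $J=\{-n/2,\dots,n/2-1\}$. Then
$$
\ch(V_n)=\sum_{k\in J^g}\exp\Big(\frac{\ell_k-\T}{n}-\frac{\lambda_1}2\Big),\qquad
\ell_k:=\sum_i\frac{(k_i+1)^2a_i+k_i^2b_i}{2}.
$$
\end{prop}
\begin{proof}
The class $\mu^*\T+(n-1)p'^*\T$ is $p$-ample. By relative Kodaira vanishing and flatness, $V_n$ is a vector bundle. Over the interior it has the basis
$$
\vartheta_k=\sum_{j\equiv k\bmod n}\e\Big(\frac{j^t\tau j}{2n}+\frac{j^tz}{n}+j^tz'\Big),\qquad k\in J^g .
$$
Put $m_k=\e(k^t\tau k/2n+k^tz/n)$. We claim that the sections $s_k=\vartheta_k/m_k$ form a frame of $V_n$ on the basic chart.

A monomial is a regular section of $M_n$ when its order is at least $-\sum\eta_i(y_i)$, where
$$
\eta_i(y)=\psi_i(a_i+y)-\psi_i(a_i)+(n-1)\psi_i(y).
$$
This function is convex and vanishes at $0$. It has slope $1-n/2$ on $[-a_i,0]$ and slope $n/2$ on $[0,b_i]$. Hence $k_iy+\eta_i(y)\ge0$ for $k_i\in J$, and $w'^k$ is regular. So is $s_k$, which is the sum of the lattice translates of $w'^k$. Conversely, a regular section is a holomorphic function on the locus $w'\in(\CC^*)^g$, where all $\eta_i$ vanish. Its coordinate along $s_k$ is its Laurent coefficient at $w'^k$, which is holomorphic. This proves the claim.

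Let $H$ be the complex span of the $\vartheta_k$, and let $N=n^g$. By the theta transformation law, $\Sp_{2g}(\ZZ)\ltimes\ZZ^{2g}$ preserves $H$ up to a common factor of automorphy, of weight $1/2$ and of index $1/2n$ in $z$, and a subgroup of finite index acts through this factor alone. So on a finite \'etale cover of $\calX_g$ we have
$$
V_n\otimes\mathcal K\cong H\otimes\calO,\qquad \mathcal K^{2n}\cong(\det\EE)^n\otimes\calL .
$$
Normalize $X$ in this cover, and choose a smooth toroidal modification $\widetilde X$ on each of whose cones the $\ell_k$ are totally ordered. The multiset of the $\ell_k$ is invariant under permuting the pairs $(a_i,b_i)$, and under $a_i\leftrightarrow b_i$ (send $k_i$ to $-1-k_i$). The sorted functions $\ell_{(1)}\le\dots\le\ell_{(N)}$ therefore define $\QQ$-divisors on $\widetilde X$.

The bundle $V_n$ now behaves like a toric vector bundle (compare \cite{Pay}). Near any point of $\widetilde X$, the space $H$ has a basis $m_{(j)}s_{(j)}$, where the $s_{(j)}$ form a frame and $m_{(j)}$ divides $m_{(j+1)}$. Countably many such bases suffice. Choose a basis $f_1,\dots,f_N$ of $H$ whose leading principal minors with respect to all of them are nonzero. Then $f_1\wedge\dots\wedge f_j$ is locally $m_{(1)}\cdots m_{(j)}$ times a nowhere vanishing section. Hence the flag defined by the $f_j$ extends to a flag of subbundles of $V_n$ on $\widetilde X$.

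Let $Q_j$ be its $j$-th quotient. Then $f_j^{2n}$ is a rational section of $Q_j^{2n}\otimes(\det\EE)^n\otimes\calL$. Since $\calL$ is generated by $\prod u_i^{-1}$, the divisor of this section is that of $m_{(j)}^{2n}\prod u_i$, which is $2\ell_{(j)}$. Thus $c_1(Q_j)=(\ell_{(j)}-\T)/n-\lambda_1/2$. This proves the formula on $\widetilde X$, and pullback to $\widetilde X$ is injective on rational Chow groups.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
We may take $r=g$. By Proposition~\ref{prop:theta}, for even $n\ge2$ we have
$$
(-1)^g\ch_g(V_n)=\frac1{n^g}\sum_{k\in J^g}\frac{(\T+n\lambda_1/2-\ell_k)^g}{g!}.
$$
The left hand side is a polynomial in $n\ge0$ by Grothendieck--Riemann--Roch. On the right hand side, each average
$$
\frac1n\sum_{k\in J}k^m=\frac{B_{m+1}(n/2)-B_{m+1}(-n/2)}{(m+1)n}
$$
is a polynomial in $n$ with constant term $B_m$. Setting $n=0$ and using Lemma~\ref{lem:V0} gives \eqref{eq:main}.

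On $\calX_g^{[r]}$ the product in \eqref{eq:main} is a symmetric function of the $r$ vectors $(a_i+b_i,a_ib_i)$. Such functions are generated by the power sums $p_{k,l}$ with $k+l\le r$ \cite[Chapter II]{Wey}.
\end{proof}

\section{Characters of the cohomology of $\calX_d'$}\label{sec:characters}
Let $K=\QQ[c,\epsilon]/(\epsilon^2)$, with $c$ and $\epsilon$ of degree one, and let $K(d)=K/K^{>d}$. Let $\iota:\calX_d'\to\calX_{d+1}'$ be the product with the origin of a fixed elliptic curve. The next proposition concerns the full cohomology ring, and not only its tautological part.

\begin{prop}\label{prop:chi}
For $d\ge1$ there are ring homomorphisms $\chi_d:H^*(\calX_d')\to K(d)$, sending $H^{2k}$ to degree $k$ and odd classes to zero, such that
\begin{enumerate}
\item $\chi_d(\T)=0$, $\chi_d(D)=\epsilon$ and $\chi_d(\Delta)=-c^2$;
\item $\chi_d\circ\iota^*$ is the reduction of $\chi_{d+1}$ to $K(d)$.
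\end{enumerate}
\end{prop}
\begin{proof}
The stack $\calX_1'=\overline{\mathcal M}_{1,2}$ has no odd cohomology. On $H^2$ we let $\chi_1$ be $2\epsilon$ times the degree on the zero section. It sends $\lambda_1,\T,D$ to $\epsilon/12,0,\epsilon$.

\emph{Step 1: projection.} Let $d\ge3$ and $h=d-1$. In the decomposition \eqref{eq:DM} of $H^*(\calX_h^2)$, discard the terms with $p\ge3$, and project each $R^q$ onto its invariants. This defines
$$
\rho:H^*(\calX_h^2)\to(\mathsf R/I)[\lambda_1]/(\lambda_1^2).
$$
There are no terms with $p=1$, and multiplication by an invariant preserves isotypic components. So $\rho$ is a ring homomorphism. It kills odd classes and commutes with $s$. For $d=2$ we let $\rho$ be the restriction to a fiber, with values in $\mathsf R/I$, and we omit $\lambda_1$ in Step 2.

\emph{Step 2: lifting.} Let $\alpha\in H^{2k}(\calX_d')$ with $k\le d$, and let $\alpha_0+\xi\alpha_1$ be its pullback to $\widetilde Y$. An \emph{admissible lift} of $\alpha$ is an expression $A+\xi B$, where $A,B\in\mathsf R[\lambda_1]/(\lambda_1^2)$ are homogeneous representatives of $\rho(\alpha_0),\rho(\alpha_1)$ satisfying
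\begin{equation}\label{eq:adm}
s(A)=A+PB .
\end{equation}
We claim that an admissible lift exists, and is unique up to adding a multiple of $T_2^d$.

The ideal $I$ starts in degree $d$, so for $k<d$ the claim follows from \eqref{eq:glue}. For $k=d$, the element $B$ is unique, $A$ is unique modulo the degree $d$ part $I_d$ of $I$, and $s(A)-A-PB\in I_d$. Write
$$
(T_1+nP+n^2T_2)^d=\sum_{j=0}^{2d}C_jn^j .
$$
The $C_j$ form a basis of $I_d$, with $C_0=T_1^d$ and $C_{2d}=T_2^d$. The shift acts on this polynomial as $n\mapsto n+1$. Thus $s-1$ has kernel $\QQ T_2^d$ on $I_d$. Its image is spanned by $C_1,\dots,C_{2d}$, and so consists of the elements of $I_d$ that do not involve the monomial $T_1^d$. Now $s(A)-A-PB$ vanishes modulo $(P,T_2)$, so it lies in this image. This proves the claim.

Define $\chi_d(\alpha)$ to be the value of $A$ at
$$
T_2=-\epsilon/2,\qquad P=c-\epsilon/2,\qquad T_1=P/2,\qquad\lambda_1=\epsilon/12 .
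$$
This is well defined, because $\epsilon^d=0$. Condition \eqref{eq:adm} says that two ring homomorphisms agree on $A+\xi B$, where we multiply using $\xi^2=\xi P$. So sums and products of admissible lifts are admissible, and $\chi_d$ is a ring homomorphism. The expressions \eqref{eq:restrict} are admissible, which gives (1).

\emph{Step 3: a correction for $d=2$.} The solutions of \eqref{eq:adm} of degree one that do not involve $\lambda_1$ are spanned by the lifts of $\T$ and $D$. Hence $\chi_2$ maps $H^2$ to $\QQ\epsilon$. We redefine $\chi_2$ on $H^2$ to be $\chi_1\circ\iota^*$. The new values also lie in $\QQ\epsilon$, and $\epsilon^2=0$, so $\chi_2$ is still a ring homomorphism satisfying (1).

\emph{Step 4: compatibility.} Property (2) now holds for $d=1$. It holds on $H^2$ for all $d$, since every $\chi_d$ sends $\lambda_1,\T,D$ to $\epsilon/12,0,\epsilon$.

Let $d\ge3$. The restriction $H^*(\calX_{h+1}^2)\to H^*(\calX_h^2)$ preserves the bigrading. It commutes with $\rho$, because $H^2(\calA_{h+1},V)=0$ for nontrivial $V$. So an admissible lift of $\alpha$ is also one of $\iota^*\alpha$, and (2) follows.

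Finally, let $d=2$ and $\alpha\in H^4(\calX_3')$. Setting $\lambda_1=0$ in an admissible lift of $\alpha$ gives one of $\iota^*\alpha$. The omitted term is $\lambda_1$ times a combination of the lifts of $\T$ and $D$, and its value is a multiple of $\epsilon^2=0$.
\end{proof}

\section{A primitive homology class}\label{sec:primitive}
The top components of the $\chi_d$ behave like a sequence of divided powers in a Hopf algebra, and we use the classical fact that the logarithm of such a sequence is primitive. What matters here is that the term of degree $g$ in the logarithm is realized already in dimension $g$.

\begin{prop}\label{prop:indec}
For every $g\ge1$, the class $Z_g$ is indecomposable in $H^*(\calX_g^{[\lceil g/2\rceil]})$.
\end{prop}
\begin{proof}
Write $H_{\rm ev}$ for homology in even degrees, and put
$$
\calH_g=H_{\rm ev}(\calX_g^{[\lfloor g/2\rfloor]})[c]\ \oplus\ \epsilon\,H_{\rm ev}(\calX_g^{[\lceil g/2\rceil]})[c].
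$$
The maps \eqref{eq:product}, together with pushforward under open inclusions, make $\calH=\prod_{g\ge0}\calH_g$ a commutative $K$-algebra. Define $\calH^{(2)}$ in the same way, with each space replaced by its square. The diagonals induce a ring homomorphism $\operatorname{diag}_*:\calH\to\calH^{(2)}$. Let $\sigma\in\calH_1$ be the class of a point. For $u\in\calH_g$, the formulas $j_1(u)=u\times\sigma^g$ and $j_2(u)=\sigma^g\times u$ define two more ring homomorphisms $\calH\to\calH^{(2)}$.

The restriction of $\chi_d$ to $H^{2d}$ is an element $\gamma_d\in H_{2d}(\calX_d')\otimes K$. As $\gamma_1$ is a multiple of $\epsilon$, each $\gamma_d$ defines an element of $\calH_d$. Put $\gamma_0=1$ and $\gamma=\sum\gamma_d$. By Proposition~\ref{prop:chi}(2), the restriction of $\chi_d$ to $H^{2i}$ is $\sigma^{d-i}\gamma_i$. Since $\chi_d$ is multiplicative and kills odd classes, the K\"unneth formula gives
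$$
\operatorname{diag}_*\gamma_d=\sum_{i+j=d}\sigma^j\gamma_i\times\sigma^i\gamma_j .
$$
In other words, $\operatorname{diag}_*\gamma=j_1(\gamma)j_2(\gamma)$. Let $\nu_g\in\calH_g$ be the $g$-th component of $\log\gamma$. Taking logarithms, we get
$$
\operatorname{diag}_*\nu_g=\nu_g\times\sigma^g+\sigma^g\times\nu_g .
$$
Hence $\nu_g$ pairs to zero with every decomposable class on $\calX_g^{[\lceil g/2\rceil]}$.

It remains to see that $\langle Z_g,\nu_g\rangle\ne0$ in $K$. Pairing with the zero sections is multiplicative on $\calH$, by \eqref{eq:product}. By \eqref{eq:main} and Proposition~\ref{prop:chi}(1), $\langle Z_d,\gamma_d\rangle$ is the degree $d$ part of
$$
\Phi:=F(\tfrac\epsilon2+c,\tfrac\epsilon2-c)
=\mathfrak B\exp\big(-(t+\tfrac12)c-\tfrac\epsilon2(t+\tfrac12)^2-\tfrac\epsilon8\big).
$$
Therefore $\langle Z_g,\nu_g\rangle=[\log\Phi]_g$. We have $\Phi=\varphi-\epsilon(\varphi/8+\varphi''/2)$, where
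$$
\varphi(c)=\mathfrak B\,e^{-(t+1/2)c}=\frac{c/2}{\sinh(c/2)} .
$$
Differentiating gives
$$
\frac{\varphi'}{\varphi}=\frac1c-\frac12\coth\frac c2,\qquad
\frac{\varphi''}{\varphi}=\frac14-\Big(\frac{d}{dc}+\frac1c\Big)\coth\frac c2 .
$$
Using $\coth(c/2)=2\sum_{m\ge0}B_{2m}c^{2m-1}/(2m)!$, we obtain
$$
\log\Phi=-\frac{\epsilon}{12}-\sum_{m\ge1}\frac{B_{2m}}{2m\,(2m)!}\,c^{2m}+\sum_{m\ge2}\frac{B_{2m}}{(2m-1)!}\,\epsilon\,c^{2m-2}.
$$
There is exactly one term in each positive degree, and it is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Put $k=\min(g,2r)$. Part (1) gives $\kappa(\calX_g^{[r]})\le k$. For the lower bound, fix a ppav $A$ of dimension $g-k$. As $\lceil k/2\rceil\le r$, we can pull back along
$$
\calX_k^{[\lceil k/2\rceil]}\times A\to\calX_g^{[r]} .
$$
The class $Z_g$ pulls back to $Z_k\otimes[\mathrm{pt}]$. A polynomial in classes of degree less than $2k$ pulls back into $S\otimes H^*(A)$, where $S$ is the subalgebra generated by the classes of degree less than $2k$ on the first factor. By Proposition~\ref{prop:indec}, $Z_k\notin S$.
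\end{proof}

\section{The semiabelian scheme}\label{sec:semi}
On each cone of $\calG_g^{[r]}$, one of $a_i,b_i$ vanishes for every $i$. So \eqref{eq:main} restricts to
\begin{equation}\label{eq:G}
Z_g=\Big[e^\T\prod_if(x_i)\Big]_g,\qquad f(x)=F(0,x)=1-\sum_{j\ge1}\frac{|B_{2j}|}{2^jj!}\,x^j .
\end{equation}
Every coefficient of positive degree in $\log f$ is negative. Writing $p_j=\sum x_i^j$, we see that $[\prod f(x_i)]_j$ is a nonzero multiple of $p_j$ plus a polynomial in $p_1,\dots,p_{j-1}$.

The cycles of Section~\ref{sec:primitive} do not lie in $\calG_g^{[r]}$, so a different argument is needed. Algebraic classes on a smooth stack lie in the lowest weight part $W_kH^k$ of cohomology, and we first determine this part in low degree. Bounds of this kind are obtained in \cite{CPT} from Arthur's classification, which we do not need here.

\begin{prop}\label{prop:pure}
For $k<2h-2$ and any $s$, the space $W_kH^k(\calX_h^s)$ is spanned by polynomials in Hodge, theta and Poincar\'e classes.
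\end{prop}
\begin{proof}
By \eqref{eq:DM}, it suffices to show the following for $p<2h-2$ and $V$ irreducible: the lowest weight part of $H^p(\calA_h,V)$ is zero if $V$ is nontrivial, and consists of polynomials in the $\lambda_i$ if $V$ is trivial. This part is the image of the intersection cohomology of the Satake compactification \cite{Sai}. By \cite{Loo}, \cite{SS} and \cite{BC}, the latter is a sum of relative Lie algebra cohomology groups of $\pi\otimes V$, where $\pi$ runs over the discrete spectrum of $L^2(\Sp_{2h}(\ZZ)\backslash\Sp_{2h}(\RR))$. The trivial $\pi$ contributes only for trivial $V$, and gives the polynomials in the $\lambda_i$.

By \cite{VZ}, any other $\pi$ that contributes is a module $A_{\mathfrak q}(\mu)$ with Levi subgroup $\Sp_{2h-2n}(\RR)\times\prod U(n_i,n_i')$, where $1\le n=\sum(n_i+n_i')\le h$. Its cohomology starts in degree
$$
p_0=nh-\binom n2-\sum n_in_i' .
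$$
Suppose $n\ge2$. From $h\ge n$ and $\sum n_in_i'\le n^2/4$ we get $p_0-(2h-2)\ge(n-2)(n-4)/4>-1$. Thus $p_0\ge2h-2$, and $\pi$ does not contribute.

Suppose $n=1$. Then $p_0=h$, so $h\ge3$. In this case $\pi$ or its conjugate is a lowest weight module, with lowest weight of the form $(m+1,1,\dots,1)$. It gives a nonzero holomorphic modular form for $\Sp_{2h}(\ZZ)$ of weight $\operatorname{Sym}^m\otimes\det$. A form of weight $(k_1\ge\dots\ge k_h)$ with $2k_h<h$ is singular \cite{Wei}, that is, its Fourier coefficients at positive definite matrices vanish.

A singular matrix is equivalent to one supported on the first $h-1$ basis vectors $e_1,\dots,e_{h-1}$. The coefficient at such a matrix is invariant under all elements of $\operatorname{GL}_h(\ZZ)$ that fix these vectors. Invariance under the unipotent ones puts it in $\operatorname{Sym}^m\langle e_1,\dots,e_{h-1}\rangle\otimes\det$. The reflection $e_h\mapsto-e_h$ acts on this space by $-1$, so the coefficient is zero. The form therefore vanishes, which is a contradiction.
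\end{proof}

\begin{prop}\label{prop:taut}
For $k<2g-2$, the space $W_kH^k(\calG_g^{[r]})$ is spanned by polynomials in $\T$, the $\lambda_i$ and the $p_i$.
\end{prop}
\begin{proof}
We use induction on $r$, the case $r=0$ being Proposition~\ref{prop:pure}. Let $S$ be the stratum of torus rank $r$, and let $h=g-r$. The Gysin sequence gives an exact sequence
$$
W_{k-2r}H^{k-2r}(S)\to W_kH^k(\calG_g^{[r]})\to W_kH^k(\calG_g^{[r-1]}).
$$
We have $S=[\widetilde S/(\{\pm1\}\wr S_r)]$, where $\widetilde S\to\calX_h^{r+1}$ is the product of the $\CC^*$-bundles associated with the Poincar\'e bundles $P_{ij}$, $0\le i<j\le r$. Their fiber coordinates are $w_j$ and $\e(\tau_{ij})$. On $\widetilde S$ the classes $P_{ij}$ vanish, $\T$ restricts to the theta class $T_0$, and the normal class $x_i$ of the $i$-th branch is $-2T_i$ (see \cite{GHT} for this description of the strata).

As $\widetilde S$ is open in a vector bundle, its lowest weight cohomology comes from $\calX_h^{r+1}$. Since $k-2r<2h-2$, Proposition~\ref{prop:pure} applies. Averaging over the group, we see that $W_{k-2r}H^{k-2r}(S)$ is spanned by monomials in $\T$ and the $\lambda_i$, multiplied by symmetric polynomials $\phi(x_1,\dots,x_r)$. The Gysin image of $\phi$ is the class of $x_1\cdots x_r\,\phi$, which is a polynomial in the $p_i$.
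\end{proof}

The next lemma uses the $\lambda_g$-pairing argument of \cite{CMOP}.

\begin{lem}\label{lem:lambda}
The square-free monomials in $\lambda_1,\dots,\lambda_{h-1}$ are linearly independent in $H^*(\calA_h)$, and $D^h\ne0$ in $H^{2h}(\calA_h')$.
\end{lem}
\begin{proof}
This is clear for $h=1$, so let $h\ge2$. On a smooth projective toroidal compactification, the square-free monomials in $\lambda_1,\dots,\lambda_h$ are independent in cohomology \cite{vdG}. Suppose that a class $\alpha$ vanishes on the locus of torus rank at most $\varrho$. By \cite[8.2.8]{Del}, it is a sum of Gysin images from smooth projective varieties mapping to the locus of torus rank greater than $\varrho$. After an alteration, the semiabelian scheme over such a variety contains a split torus of rank $\varrho+1$ \cite[I.2]{FC}. Then $\EE$ has a trivial quotient of that rank, and so $\alpha\lambda_{h-\varrho}=0$.

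Taking $\varrho=0$ gives the first claim. Taking $\varrho=1$ shows that $\lambda_h\ne0$ on $\calA_h'$. Restricting \eqref{eq:G} to the zero section, whose normal bundle is $\EE^\vee$, shows that $\lambda_h$ is a multiple of $D^h$ there (this relation is due to \cite{EvdG}). The second claim follows.
\end{proof}

Let $\Lambda$ be the quotient of $\QQ[\lambda_1,\lambda_2,\dots]$ by Mumford's relations $c(\EE)c(\EE^\vee)=1$. It is spanned by the square-free monomials.

\begin{prop}\label{prop:independent}
Let $1\le j\le\min(g-1,r)$, and let $t\in\Lambda[p_1,\dots,p_j]$ be a nonzero formal polynomial of degree $j$. Then $\T^{g-j}t\ne0$ in $H^{2g}(\calG_g^{[r]})$.
\end{prop}
\begin{proof}
Write $t=\sum_\nu t_\nu m_\nu$, where $t_\nu\in\Lambda$ and $m_\nu$ is the monomial symmetric function of the partition $\nu$. Choose $\mu=(\mu_1,\dots,\mu_l)$ with $t_\mu\ne0$ and $|\mu|$ minimal, and put $h=g-|\mu|$. Since $l\le j\le r$, the zero sections and the product maps give a morphism
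$$
\calA_{\mu_1}'\times\dots\times\calA_{\mu_l}'\times\calX_h\to\calG_g^{[r]} .
$$
It pulls back $\T$ to the theta class of the last factor, and $m_\nu$ to $m_\nu(D_1,\dots,D_l)$.

Consider the K\"unneth component of $\T^{g-j}t$ of multidegree $(2\mu_1,\dots,2\mu_l,2h)$. By the minimality of $|\mu|$, a term $t_\nu m_\nu$ contributes only if $|\nu|=|\mu|$ and all of its Hodge classes are placed on the last factor. The multidegree then forces $\nu=\mu$. So the component equals
$$
D^{\mu_1}\otimes\dots\otimes D^{\mu_l}\otimes\T^{g-j}t_\mu .
$$
We have $\deg t_\mu=j-|\mu|<h$ and $g-j\le h$, and $\T^h$ has degree $h!$ on the fibers of $\calX_h\to\calA_h$. By Lemma~\ref{lem:lambda}, every factor is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semi}(1)]
Put $j=\min(g-1,r)$, and suppose that $Z_g$ is a polynomial in Chow classes of codimension less than $j$. By Proposition~\ref{prop:taut}, its cohomology class is then a polynomial in $\T$, the $\lambda_i$, and $p_1,\dots,p_{j-1}$. Subtracting this from \eqref{eq:G} gives a relation $\sum_i\T^{g-i}t_i=0$, in which $t_j$ contains $p_j$ with nonzero coefficient.

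Multiplication by $2$ is an endomorphism of $\calG_g^{[r]}$. It multiplies $\T$ by $4$ and fixes the classes pulled back from the base. So each term of the relation vanishes separately. This contradicts Proposition~\ref{prop:independent}.

For the upper bound, \eqref{eq:G} is a polynomial in $\T$ and the elementary symmetric functions $e_1,\dots,e_r$ of the $x_i$. This settles the case $r<g$. For $r=g$, the normalized closure of the stratum of rank $g-1$ in $\calA_g^{[g]}$ maps to $\calA_1'$ by the remaining coordinate $\tau_{gg}$, compatibly with $\lambda_1$. Pulling back the relation $12\lambda_1=D$ and pushing it forward gives $12\lambda_1e_{g-1}=g\,e_g$. So $e_g$ is not needed.
\end{proof}

\section{The second Voronoi compactification}\label{sec:voronoi}
The upper bound over all of $\oAg$ follows from translation invariance, with no need to describe the cones.

\begin{prop}\label{prop:voronoi}
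There are classes $\beta_i\in A^i(\oAg)$, and a class $\theta\in A^1(\oGg)$ trivial along the zero section, such that $Z_g=\sum_{i=0}^g\theta^{g-i}\beta_i$.
\end{prop}
\begin{proof}
Let $\pi:\mathcal Y\to\oAg$ be Alexeev's flat projective family, with its action of $\oGg$ and its polarization $L$. On $\oGg\times_{\oAg}\mathcal Y$ consider the first projection $p$, the automorphism $a(z,y)=(z,zy)$, and the bundle $\calN=a^*L\otimes L^{-1}$. By the theorem of the square \cite[\S4.1]{Ale}, $a^*\calN\otimes\calN^{-1}$ is trivial on the fibers of $p$, which are reduced and connected. It is thus the pullback of a line bundle $Q$ on $\oGg$, which is trivial along the zero section. Put $\theta=c_1(Q)/2$. By induction on $m$,
\begin{equation}\label{eq:square}
(a^m)^*L=L\otimes\calN^m\otimes p^*Q^{m(m-1)/2}.
\end{equation}

Identities between rational operational classes can be checked after a proper surjective base change. We may therefore verify the ones below over a smooth projective base. The class
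$$
C(k,l)=\ch Rp_*(L^k\otimes\calN^l)
$$
is a polynomial in $k$ and $l$. The coefficients $C_i$ of $C(k,0)=\sum C_ik^i$ are rational combinations of the classes $\ch R\pi_*L^k$, so they come from $A^*(\oAg)$. As $a$ commutes with $p$, equation \eqref{eq:square} gives
$$
C(k,mk)=e^{-km(m-1)\theta}\,C(k,0).
$$
This is an identity of polynomials in $k$ and $m$. Substituting $m=1/k$ and taking the constant term in $k$, we find
$$
C(0,1)=e^\theta\sum_i\frac{(-\theta)^i}{i!}\,C_i .
$$
By Lemma~\ref{lem:acyclic}, $Rp_*\calN$ is supported on the zero section. As in Lemma~\ref{lem:V0}, the degree $g$ part of $C(0,1)$ is therefore $(-1)^gZ_g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semi}(2)]
The lower bound follows from part (1), by restricting to $\calG_g^{[g]}$. Restricting Proposition~\ref{prop:voronoi} to the zero section gives $\beta_g=(-1)^g\lambda_g$. The other terms of the sum are decomposable, since $g\ge2$. So $Z_g$ is decomposable if $\lambda_g$ is. The converse follows by restricting to the zero section again. For even $g$, the degree $g$ part of the relation $c(\EE)c(\EE^\vee)=1$, which holds in the Chow ring by \cite{EV}, reads
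$$
2\lambda_g=\sum_{i=1}^{g-1}(-1)^{i-1}\lambda_i\lambda_{g-i},
$$
so $\lambda_g$ is decomposable.
\end{proof}

\end{document}
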